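\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{const}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Qo}{\mathcal{Q}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\newcommand{\KR}{\mathrm{KR}}
\newcommand{\kr}{\mathrm{kr}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\TC}{\mathrm{TC}}
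\newcommand{\TCR}{\mathrm{TCR}}
\newcommand{\THR}{\mathrm{THR}}
\newcommand{\Met}{\mathrm{Met}}
\newcommand{\Nor}{\mathrm{Nor}}
\newcommand{\Pn}{\mathrm{Pn}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cofib}{\mathrm{cofib}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Real K-theory and real topological cyclic homology of henselian pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove real versions of the theorems of McCarthy and of Clausen--Mathew--Morrow, without assuming that $2$ is invertible. The real cyclotomic trace is a $p$-adic equivalence on relative terms for a nilpotent ideal in a ring with anti-involution, and for a henselian ideal in a commutative ring with involution, provided that symmetric elements lift. This holds for every real lift of the cyclotomic trace. As applications, we identify real $K$-theory with real topological cyclic homology on strictly henselian rings, prove continuity, and determine the real $K$-theory of truncated polynomial algebras.
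\end{abstract}
\maketitle

\section{Introduction}

Many computations in the algebraic $K$-theory of singular rings rest on one of two comparison theorems. McCarthy \cite{McC} proved that the cyclotomic trace $K(A,I)\to \TC(A,I)$ is a $p$-adic equivalence if $I$ is a nilpotent ideal of a ring $A$; see \cite{DGM} for the integral statement and for ring spectra. Clausen, Mathew, and Morrow \cite[Theorem A]{CMM} proved the same for every henselian pair $(A,I)$ of commutative rings.

\medskip

Hermitian $K$-theory is encoded in a $\Z/2$-spectrum $\KR$, and $\TC$ has a matching refinement $\TCR$. The latter has become computable. Dotto, Moi, and Patchkoria \cite{DMP} found a formula for its geometric fixed points, and Quigley and Shah \cite{QS} described it in the style of Nikolaus--Scholze. Park \cite{Par} filtered it by equivariant suspensions of syntomic cohomology, and Angelini-Knoll, Kong, and Quigley \cite{AKQ} extended this to ring spectra.

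To pass from these results to hermitian $K$-theory, one needs real versions of the two comparison theorems. The applications in \cite{Par} are conditional on the first one. If $2$ is invertible, then the geometric fixed points of both relative terms vanish, so the difficulty lies entirely at the prime $2$.

\medskip

In this article we prove both comparison theorems. A \emph{pair} $(A,I)$ is a ring with anti-involution together with an invariant two-sided ideal. It is \emph{admissible} if every symmetric element of $A/I$ lifts to a symmetric element of $A$. This is automatic if the involution is trivial or if $A\to A/I$ has an equivariant section. We write $\kr$ for connective real $K$-theory. A \emph{real trace} is any natural map $\kr\to\TCR(-;p)$ lifting the cyclotomic trace; one is constructed by Dotto \cite[Appendix A]{Dot}.

\begin{thm}[Theorem \ref{main}]\label{intro.1}
Let $p$ be a prime, and let $(A,I)$ be an admissible pair. Assume that
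\begin{enumerate}
\item[\textup{(1)}] $I$ is nilpotent, or
\item[\textup{(2)}] $A$ is commutative and $(A,I)$ is henselian.
\end{enumerate}
Then $\kr(A,I)\simeq\KR(A,I)$, and every real trace induces an equivalence of $\Z/2$-spectra
\[
\KR(A,I;\Z_p)\simeq \TCR(A,I;\Z_p).
\]
\end{thm}

The fixed points of $\KR$, $\Sigma^{2-2\sigma}\KR$, and $\Sigma^{4-4\sigma}\KR$ are the Grothendieck--Witt spectra of symmetric, alternating, and quadratic forms. Hence the theorem covers all three.

\medskip

Harpaz, Nikolaus, and Shah have announced a real trace for all Poincar\'e $\infty$-categories. They have also announced that it identifies normal $L$-theory with the geometric fixed points of $\TCR$, as conjectured by Nikolaus; see \cite[Introduction]{DMP} and \cite[\S 1.1]{QS}. For their trace, this would give case (1), also for ring spectra, which Theorem \ref{intro.1} does not treat. Their work is still described as forthcoming in \cite{CDH4}. We know of no written proof, and we do not use it.

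Case (2) is not part of the announcement as far as we know, although for their trace it could be derived from it using \cite{CMM} and the rigidity of quadratic $L$-theory. The independence of the choice of the trace, and the method that gives it, appear to be new.

\medskip

The proof has two parts. The first is the following equivalence, which makes no reference to a trace.

\begin{thm}[Corollary \ref{normal.3}]
For a connective ring spectrum with anti-involution $A$, there is a natural equivalence $L^n(A)\simeq \Phi^{\Z/2}\TCR(A;2)$.
\end{thm}

This statement belongs to the announcement above. Its substance is Weiss's computation of normal $L$-groups by chain bundles \cite{Wei}, and our proof is a homotopy coherent form of his argument.

An abstract equivalence does not give Theorem \ref{intro.1}, since it need not be compatible with the trace on underlying spectra. It does turn a real trace into a natural \emph{endomorphism} of the functor $F:=\Phi^{\Z/2}\TCR(-;2)$ on a category of complete pairs. The second part of the proof shows that such an endomorphism is controlled by the dual numbers.

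\begin{thm}[Theorem \ref{endo.1}]
A natural endomorphism of $F$ on complete pairs is an equivalence if, for every $i\geq 0$, it is nonzero on the image of
\[
\pi_{2i}F(\F_2[[y]],(y))\to \pi_{2i}F(\F_2[y]/y^2,(y)).
\]
\end{thm}

For a real trace, the hypothesis is checked with the discriminant of the form $\langle 1+y\rangle$. To prove the theorem, we compute $F$ for noncommutative power series rings and find one class that generates everything under substitution. The computation is modeled on those of Connolly--Ranicki \cite{CR} for polynomial rings and of Dotto \cite{Dot} for fields. The passage from $\F_2$ to $\Z$ follows Dundas's descent argument \cite{Dun}, and the passage to henselian pairs uses Artin approximation as in \cite{CMM}.

\medskip

Among the consequences are the following. The first one proves the equivalences assumed in \cite[Remark 10.6]{Par}.

\begin{thm}[Theorem \ref{app.1}]
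Let $A$ be a henselian local ring with residue field $k$ of characteristic $p$. If $k$ is perfect, then $\kr(A;\Z_p)\simeq\tau_{\geq 0}\TCR(A;\Z_p)$. If $k$ is separably closed, then $\kr(A;\Z_p)\simeq\TCR(A;\Z_p)$.
\end{thm}

\begin{thm}[Theorem \ref{app.4}]
For a perfect field $k$ of positive characteristic and $e\geq 1$, there is an equivalence of $\Z/2$-spectra
\[
\KR(k[x]/x^e,(x))\simeq\bigoplus_{t\geq 1}\Sigma^{t-1+t\sigma}\rH\ul{\W_{et}(k)/V_e\W_t(k)}.
\]
\end{thm}

\subsection*{Convention}
Involutions on rings are anti-involutions, written $a\mapsto\ol a$. Commutative rings carry the trivial involution unless another one is allowed explicitly, as it is in Theorem \ref{intro.1}. For a functor $E$ of rings, $E(A,I)$ is the fiber of $E(A)\to E(A/I)$, and $E(-;\Z_p)$ is the $p$-completion. A spectrum is $n$-connective if its homotopy groups vanish in degrees less than $n$. Tensor products of spectra are derived.

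\section{Reminders on real \texorpdfstring{$K$}{K}-theory and real topological cyclic homology}

We write $i^*$ and $\Phi$ for the underlying spectrum and the geometric fixed points of a $\Z/2$-spectrum. They preserve colimits and are jointly conservative. For an abelian group $V$ with involution, $\rH\ul V$ is the Eilenberg--MacLane spectrum of the fixed point Mackey functor. We have $\Phi\rH\ul V\simeq\tau_{\geq 0}V^{t\Z/2}$.

Let $(\cC,\Qo)$ be a Poincar\'e $\infty$-category \cite{CDH1} with duality $D$, bilinear part $B(X,Y)=\hom(X,DY)$, and linear part $\Lambda$. There is a fiber sequence
\[
\Qo^q(X):=B(X,X)_{h\Z/2}\to\Qo(X)\xrightarrow{\ell}\Lambda(X).
\]
We set $\Qo^{[m]}:=\Sigma^m\Qo$, and $\Pn(\cC,\Qo)$ is the space of Poincar\'e objects. \emph{Normal $L$-theory} is
\[
L^n(\cC,\Qo):=\cofib(L(\cC,\Qo^q)\to L(\cC,\Qo)).
\]
We use the following results of \cite{CDH2}, for which see in particular \S\S 4.4--4.5 there.
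\begin{enumerate}
\item[(L1)] $L$ preserves pullbacks along the projection $\Met(\cC,\Qo)\to(\cC,\Qo)$ from the metabolic category, and $L(\Met(\cC,\Qo))\simeq 0$. Also $L(\cC,\Qo^{[m]})\simeq\Sigma^mL(\cC,\Qo)$.
\item[(L2)] Let $\cT_n$ be the poset of nonempty subsets of $[n]$. Let $\rho_n\cC$ be $\Fun(\cT_n^{op},\cC)$ with the hermitian structure $X\mapsto\lim_S\Qo(X_S)$. These form a simplicial Poincar\'e $\infty$-category, and $\Omega^\infty L(\cC,\Qo)\simeq\lvert\Pn(\rho_\bullet\cC)\rvert$.
\item[(L3)] There is a $\Z/2$-spectrum $\KR(\cC,\Qo)$ with $i^*\KR=K$ (connective $K$-theory), $\KR^{\Z/2}=\GW$, and $\Phi\KR=L$. We write $\Xi\colon L\to K^{t\Z/2}$ for its structure map. Also $\KR(\cC,\Qo^{[1]})\simeq\Sigma^{1-\sigma}\KR(\cC,\Qo)$.
\end{enumerate}

Let $A$ be a ring spectrum with anti-involution. We assume it is connective, meaning that $i^*A$ and $\Phi A$ are. The norm $NA$ acts on $A$, which makes $M=M(A):=\Phi A$ a left $A$-module. For a left module $Z$, let $\ol Z$ be the associated right module, and set
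\[
G(Z):=(A\otimes_{NA}NZ)^{\Z/2}.
\]
The maps to the underlying spectrum and to the geometric fixed points are
\[
f\colon G(Z)\to\ol Z\otimes_AZ,\qquad r\colon G(Z)\to\ol Z\otimes_AM.
\]
The fiber of $r$ is $(\ol Z\otimes_AZ)_{h\Z/2}$, where $\Z/2$ acts by the flip $\theta$. The functor $G$ preserves filtered colimits, and
\begin{equation}\label{sum}
G(Z\oplus Z')\simeq G(Z)\oplus G(Z')\oplus(\ol Z\otimes_AZ').
\end{equation}
On the last summand, $r=0$ and $f=1+\theta$.

The Poincar\'e structure on perfect $A$-modules is given by $\Qo(DZ)=G(Z)$, with $\ell=r$ and $\Lambda=\hom_A(-,M)$, see \cite[\S 3.2]{CDH1}. This defines $\KR(A)$, $L(A)$, $L^q(A)$, and $L^n(A)$. A discrete ring $A$ is regarded as the ring spectrum $\rH\ul A$, and then $\Qo$ is the genuine symmetric structure.

\begin{df}
We set $T(A):=\ol M\otimes_AM$ and $F(A):=\fib(r-f\colon G(M)\to T(A))$.
\end{df}

\begin{thm}[{\cite{DMPR}, \cite[Theorem A]{DMP}}]\label{DMP}
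There are natural equivalences
\[
\Phi\THR(A)\simeq T(A),\qquad\Phi\TCR(A;2)\simeq F(A),\qquad\Phi\TCR(A;p)\simeq T(A)\quad(p\text{ odd}).
\]
\end{thm}

Since $f\simeq\theta f$, the order of the two factors in the target of $r$ does not affect $F$. There are natural fiber sequences
\begin{equation}\label{built}
F(A)\to G(M)\to T(A),\qquad T(A)_{h\Z/2}\to G(M)\to T(A).
\end{equation}
Hence $F(A)$ is $(-1)$-connective. Since $T$ is a bar construction on $i^*A$ and $\Phi A$, both $T$ and $F$ commute with sifted colimits. If $A$ is discrete, then $T(A)$ is a module over $T(\Z)$, and $\pi_0T(\Z)=\F_2$. So in this case each $\pi_nF(A)$ is killed by a power of $2$.

For a discrete ring $A$, let $\kr(A)$ be the equivariant group completion of the groupoid of the free modules $A^n$ with its duality, as in \cite{DO}. The fixed points of this groupoid are the unimodular hermitian forms on the $A^n$. Regarding these as Poincar\'e objects gives a natural map $\kr(A)\to\KR(A)$. By Hebestreit--Steimle \cite[Theorem A]{HS}, $\Omega^\infty\GW(A)$ is the group completion of the unimodular forms on finitely generated projective modules. Forms on free modules are cofinal among these, so $\kr(A)\to\KR(A)$ is an isomorphism on $\ul\pi_n$ for $n\geq 1$. If $A$ is local, then $\kr(A)\simeq\tau_{\geq 0}\KR(A)$.

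\begin{df}
A \emph{real trace} at $p$ is a natural transformation $\kr\to\TCR(-;p)$, of functors from rings with involution to $\Z/2$-spectra, whose underlying map is the cyclotomic trace.
\end{df}

The trace of \cite[Appendix A]{Dot} is an example. We use nothing about its construction.

\section{Normal \texorpdfstring{$L$}{L}-theory}

In this section we identify $L^n$ with $F$, following the idea of \cite{Wei}.

\begin{const}
For a Poincar\'e $\infty$-category $(\cC,\Qo)$, let $\cE(\cC)$ be the $\infty$-category of pairs $(Z,\gamma)$ with $Z\in\cC$ and $\gamma\in\Omega^\infty\Lambda(Z)$. It has finite colimits, so it is filtered. A form $q$ on $DZ$ has an adjoint $q_\sharp\colon DZ\to Z$, and $q\mapsto q_\sharp^*\gamma$ is a map of spectra
\[
\gamma_*\colon\Qo(DZ)\to\hom(DZ,Z)\to\Lambda(DZ).
\]
We set
\[
F(\cC,\Qo):=\colim_{(Z,\gamma)\in\cE(\cC)}\fib\big(\ell-\gamma_*\colon\Qo(DZ)\to\Lambda(DZ)\big).
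\]
Reindexing by $Z\mapsto\Sigma^mZ$ gives $F(\cC,\Qo^{[m]})\simeq\Sigma^mF(\cC,\Qo)$.

For perfect $A$-modules, $\cE(\cC)$ consists of the maps $\gamma\colon Z\to M$ with $Z$ perfect, and its colimit is $M$. We have $\ell=r$ and $\gamma_*=(1\otimes\gamma)f$. Hence $F(\cC,\Qo)\simeq F(A)$ in this case.
\end{const}

\begin{thm}\label{normal.2}
There is a natural equivalence $\Omega^\infty L^n(\cC,\Qo)\simeq\Omega^\infty F(\cC,\Qo)$.
\end{thm}
\begin{proof}
Step 1. \emph{A model for $L^n$.} Consider the Poincar\'e $\infty$-category
\[
\Nor(\cC):=\Met(\cC,\Qo^{[1]})\times_{(\cC,\Qo^{[1]})}(\cC,(\Qo^q)^{[1]}).
\]
By (L1), we have $L(\Nor(\cC))\simeq L^n(\cC,\Qo)$. The construction $\Nor$ commutes with $\rho_n$, because $\Met$, shifts, pullbacks, and homotopy orbits commute with the finite limits defining $\rho_n$. Hence (L2) gives
\[
\Omega^\infty L^n(\cC,\Qo)\simeq\lvert\Pn\Nor(\rho_\bullet\cC)\rvert.
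\]

Step 2. \emph{Poincar\'e objects of $\Nor(\cC)$.} An object of $\Met(\cC,\Qo^{[1]})$ is a map $Z\to V$. Let $X\to Z$ be its fiber. By the algebraic Thom isomorphism \cite[\S 2.4]{CDH1}, the spectrum of forms on this object is
\[
\Qo(X)\times_{B(X,X)}B(X,Z),
\]
and a form is Poincar\'e if and only if its second component is an equivalence $X\to DZ$. In that case $X\to Z$ is identified with $q_\sharp$, where $q$ is the first component.

The linear part of this spectrum of forms is $\Lambda(X)$. A quadratic refinement of the induced form on $V$ is a nullhomotopy of the image of $\ell(q)$ in $\Sigma\Lambda(V)$. This is the same as a lift of $\ell(q)$ along $\Lambda(Z)\to\Lambda(X)$. Thus a Poincar\'e object of $\Nor(\cC)$ consists of $(Z,\gamma)\in\cE(\cC)$, a form $q$ on $DZ$, and a path $\ell(q)\simeq q_\sharp^*\gamma$.

Let $\cN(\cC)\to\cE(\cC)$ be the left fibration classified by $\Omega^\infty\fib(\ell-\gamma_*)$. We have shown that $\Pn\Nor(\cC)$ is naturally the core of $\cN(\cC)$. Since $\cE(\cC)$ is filtered, the realization of $\cN(\cC)$ is $\Omega^\infty F(\cC,\Qo)$.

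Step 3. \emph{The map $F(\cC)\to F(\rho_n\cC)$ is an equivalence.} The linear part of $\rho_n\cC$ is $Z\mapsto\lim_S\Lambda(Z_S)$, so $\cE(\rho_n\cC)\simeq\Fun(\cT_n^{op},\cE(\cC))$. The constant diagram functor $\cE(\cC)\to\cE(\rho_n\cC)$ is a right adjoint, and hence it is cofinal. The constant diagram functor $\cC\to\rho_n\cC$ preserves the duality. It also preserves the values of $\Qo$ and $\Lambda$, since $\cT_n$ is weakly contractible. This proves the claim.

Step 4. \emph{Conclusion.} Consider the bisimplicial space $Y_{n,k}:=\Map([k],\cN(\rho_n\cC))$. Realizing first in $k$, we see from Steps 2 and 3 that its realization is $\Omega^\infty F(\cC,\Qo)$. By Steps 1 and 2, $\lvert Y_{\bullet,0}\rvert\simeq\Omega^\infty L^n(\cC,\Qo)$. So it suffices to show that evaluation at $0$ induces an equivalence $\lvert Y_{\bullet,k}\rvert\to\lvert Y_{\bullet,0}\rvert$ for every $k$.

We show that $Y_{\bullet,k}\to Y_{\bullet,0}$ is a trivial Kan fibration of simplicial spaces, i.e., that its relative matching maps are surjective on $\pi_0$. This is enough by \cite[\S A.5.3]{SAG}. Since $\cN\to\cE$ is a left fibration, our map is a pullback of
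\[
\Map([k],\cE(\rho_\bullet\cC))\to\Map([0],\cE(\rho_\bullet\cC)),
\]
so we may treat the latter.

Let $j\colon\partial\cT_n^{op}\to\cT_n^{op}$ be the inclusion of the proper subsets. We are given a diagram $Z\colon\cT_n^{op}\to\cE(\cC)$ and a string $j^*Z\to Z_1\to\cdots\to Z_k$ of diagrams on $\partial\cT_n^{op}$. We must extend it to a string starting at $Z$. The pushouts $Z\amalg_{j_!j^*Z}j_!Z_m$ give such an extension, where $j_!$ is left Kan extension, because $j^*j_!\simeq\mathrm{id}$.
\end{proof}

\begin{cor}\label{normal.3}
For a connective ring spectrum with anti-involution $A$, there are natural equivalences of spectra $L^n(A)\simeq F(A)\simeq\Phi\TCR(A;2)$.
\end{cor}
\begin{proof}
The $\infty$-category of Poincar\'e $\infty$-categories is semiadditive \cite[\S 6.1]{CDH1}. A product preserving functor from it to connective spectra is therefore determined by its underlying functor to spaces \cite[\S 2]{GGN}. So Theorem \ref{normal.2} gives $\tau_{\geq 0}L^n\simeq\tau_{\geq 0}F$.

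Apply this to the shifts $\Qo^{[m]}$. Since $F(A)$ is $(-1)$-connective, so is $L^n(A)$. The case $m=1$ then gives $L^n(A)\simeq F(A)$. The second equivalence is Theorem \ref{DMP}.
\end{proof}

\section{Complete pairs}

\begin{df}
A \emph{complete pair} is an admissible pair $(A,I)$ with a multiplicative filtration by invariant ideals $A=\Fil^0\supset\Fil^1=I\supset\Fil^2\supset\cdots$ such that $A\cong\lim A/\Fil^n$. Morphisms preserve the involution and the filtration.
\end{df}

An admissible pair is complete for the $I$-adic filtration if $I$ is nilpotent, or more generally if $A$ is $I$-adically complete.

\begin{const}
Let $X$ and $Y$ be finite $\Z/2$-sets, and let $R$ be a commutative ring. The \emph{weight} $\lvert u\rvert$ of a word $u$ in $X\amalg Y$ is its number of letters from $Y$. Let $P_R=P_R(X,Y)$ be the product over $w\geq 0$ of the free $R$-modules on the words of weight $w$.

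This is a ring under concatenation, filtered by weight. Its involution reverses a word and applies the action to each letter. With $J:=\Fil^1$, we call $(P_R,J)$ a \emph{free pair} over $R$. A morphism from it to a complete pair $(A,I)$ of $R$-algebras is the same as a pair of equivariant maps $X\to A$ and $Y\to I$. The projection $P_R\to P_R/J=P_R(X,\emptyset)$ has an equivariant section.
\end{const}

\begin{lem}\label{complete.1}
Let $R$ be $\Z$ or $\F_2$, and let $(A,I)$ be a complete pair of $R$-algebras. Then $F(A,I)\simeq\colim F(P,J)$, where the colimit runs over the maps $(P,J)\to(A,I)$ from free pairs over $R$.
\end{lem}
\begin{proof}
The indexing category has finite coproducts, so it is sifted. The sets $A$, $A^{\Z/2}$, $I$, and $I^{\Z/2}$ are corepresented by free pairs on one orbit. By the Yoneda lemma, each is the colimit in spaces of the corresponding sets for $(P,J)$. Hence $\rH\ul A\simeq\colim\rH\ul P$ and $\rH\ul I\simeq\colim\rH\ul J$.

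Admissibility says that $\rH\ul{A/I}$ is the cofiber of $\rH\ul I\to\rH\ul A$. So $\rH\ul{A/I}\simeq\colim\rH\ul{P/J}$ as well. Now use that $F$ commutes with sifted colimits.
\end{proof}

We next compute $F$ for free pairs over $\F_2$. For an $\F_2$-algebra $A$ with involution, set
\[
E(A):=A^{\Z/2}/\{x+\ol x\}.
\]
This is a left $A$-module via $u\cdot[x]:=[ux\ol u]$.

\begin{lem}\label{complete.2}
Let $A$ be an $\F_2$-algebra with involution, let $V$ be a finite free $A$-module, and let $i\geq 0$.
\begin{enumerate}
\item[\textup{(1)}] $\pi_nG(\Sigma^iV)=0$ for $n>2i$, and $f$ identifies $\pi_{2i}G(\Sigma^iV)$ with $(\ol V\otimes_AV)^{\Z/2}$.
\item[\textup{(2)}] On $\pi_nG(\Sigma^iV)$, the map $r$ is bijective for $n<2i$. For $n=2i$ it is surjective, and its kernel is the image of $1+\theta$.
\item[\textup{(3)}] There is a natural isomorphism of $A$-modules $\pi_iM\cong E(A)$ such that $r(v\otimes xv)=v\otimes[x]$ for $v\in V$ and $x\in A^{\Z/2}$.
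\end{enumerate}
\end{lem}
\begin{proof}
The cofiber of $G(\Sigma^iV)\to(\Sigma^{2i}\ol V\otimes_AV)^{h\Z/2}$ is $\Sigma^i\ol V\otimes_A\tau_{<0}A^{t\Z/2}$, which lies in degrees less than $i$. This gives (1). The fiber of $r$ is $(\Sigma^{2i}\ol V\otimes_AV)_{h\Z/2}$, which gives (2).

For $V=A$, these statements say that $r$ induces an isomorphism $E(A)\cong\pi_iM$. Naturality of $r$ for endomorphisms of $V=A$ shows that it is $A$-linear. Naturality for the map $v\colon A\to V$ gives the formula.
\end{proof}

\begin{const}
Let $P=P_{\F_2}(X,Y)$ and $E:=E(P)$. A word $u$ with $u=\ol u$ is called a \emph{palindrome}. Let $S$ be the finite set consisting of the empty word and the fixed letters. Every palindrome is uniquely of the form $us\ol u$ with $s\in S$. Hence $E$ is a free $P$-module with basis $S$.

Set $H=H(P):=\ol E\otimes_PE$. Then $H=\prod_wH_w$, where $H_w$ has as a basis the elements
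\[
s\otimes u\cdot s'\qquad(s,s'\in S,\ u\text{ a word},\ \lvert s\rvert+2\lvert u\rvert+\lvert s'\rvert=w).
\]
Equivalently, the basis consists of the $s\otimes[v]$ with $v$ a palindrome. The flip permutes this basis by $\theta(s\otimes u\cdot s')=s'\otimes\ol u\cdot s$. We say that an element has \emph{weight $\geq w$} if it lies in $H_{\geq w}:=\prod_{w'\geq w}H_{w'}$. Such an element is a finite sum $\sum_ss\otimes[x_s]$ with $x_s\in\Fil^{w-\lvert s\rvert}$ symmetric. So morphisms of free pairs preserve the filtration $H_{\geq w}$.

Define $\phi\colon H\to H$ weight by weight, setting $\phi(s\otimes[v]):=s\otimes v\cdot s$ for palindromes $v$. This doubles weights, and it maps the basis bijectively onto its $\theta$-fixed part. In particular $1-\phi$ is invertible on $H_{\geq 1}$. We set
\[
W(P):=(1-\phi)^{-1}(1+\theta)H_{\geq 1}.
\]
This group is complete for the weight filtration, and its $w$th graded piece is $(1+\theta)H_w$ for $w\geq 1$.
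\end{const}

\begin{prop}\label{complete.3}
Let $(P,J)$ be a free pair over $\F_2$. Then $\pi_nF(P,J)=0$ if $n$ is odd or negative. For every $i\geq 0$, there is a natural embedding $\pi_{2i}F(P,J)\to H(P)$ with image $W(P)$.
\end{prop}
\begin{proof}
By Lemma \ref{complete.2}(3), all homotopy groups of $M$ are free. Hence there is a natural decomposition $\pi_nT(P)=\bigoplus_{j+k=n}H_{(j,k)}$ with $H_{(j,k)}:=\ol{\pi_jM}\otimes_P\pi_kM\cong H$. Choose a splitting $M\simeq\bigoplus_{k\geq 0}\Sigma^kE$. By \eqref{sum} and Lemma \ref{complete.2}(1),
\[
\pi_nG(M)\cong\bigoplus_{k\geq n/2}\pi_nG(\Sigma^kE)\oplus\bigoplus_{j<k,\ j+k=n}H_{(j,k)}.
\]

Let $j<k$ and $j+k=n$. On $\pi_nG(\Sigma^kE)$, the map $f$ is zero, and $r$ is an isomorphism onto $H_{(k,j)}$. On the summand $H_{(j,k)}$, the map $r$ is zero, and $f=1+\theta$. So $r-f$ maps these two summands isomorphically onto $H_{(j,k)}\oplus H_{(k,j)}$. The summands with $k>n$ vanish by Lemma \ref{complete.2}(2).

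Nothing remains if $n$ is odd. If $n=2i$, what remains is
\[
r-1\colon H^{\Z/2}\to H_{(i,i)}=H.
\]
Therefore $\pi_{2i}F(P)$ and $\pi_{2i-1}F(P)$ are the kernel and the cokernel of this map. The identifications are induced by the projection to $H_{(i,i)}$ and by its inclusion. So they are natural, and they do not depend on the splitting.

By Lemma \ref{complete.2}, we have $\ker r=(1+\theta)H$ and $r\phi=1$. The map $r-1$ respects the decomposition $H=H_0\oplus H_{\geq 1}$, and $H_0=H(P/J)$. So the relative groups are computed on $H_{\geq 1}$. There $(r-1)\phi=1-\phi$ is invertible, and hence the cokernel vanishes. Finally, an element $h\in H_{\geq 1}$ is invariant and satisfies $r(h)=h$ if and only if $h-\phi h\in(1+\theta)H$. Hence the kernel is $W(P)$.
\end{proof}

\begin{lem}\label{complete.4}
For every complete pair $(A,I)$, the spectrum $F(A,I)$ is connective.
\end{lem}
\begin{proof}
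By Lemma \ref{complete.1}, we may assume that $(A,I)$ is a free pair $(P_\Z,J)$. This pair is split, so it suffices to show $\pi_{-1}F(P_\Z,J)=0$.

The map $P_\Z\to P_{\F_2}$ is an isomorphism on $\pi_0M$, since both groups are the completed $\F_2$-span of the palindromes. Hence it is an isomorphism on $\pi_0T$. By \eqref{built}, it is surjective on $\pi_0G(M)$, and so it is an isomorphism on $\pi_{-1}F$. The same holds for $Y=\emptyset$. Proposition \ref{complete.3} finishes the proof.
\end{proof}

The first assertion below is due to Wall \cite{Wall} for adic filtrations. We recall the argument, since our filtrations are more general.

\begin{prop}\label{complete.5}
For a complete pair $(A,I)$, we have $L^q(A,I)\simeq 0$ and $\kr(A,I)\simeq\KR(A,I)$. Hence there are natural equivalences
\[
\Phi\kr(A,I)\simeq L(A,I)\simeq F(A,I).
\]
\end{prop}
\begin{proof}
The ideal $I$ lies in the radical, and finitely generated projective modules lift uniquely up to isomorphism from $A/I$ to $A$. Nonsingular $\epsilon$-quadratic forms lift too, being represented by sesquilinear forms $\psi$.

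Suppose that $\psi'-\psi=\delta$ has entries in $\Fil^n$ with $n\geq 1$. Put $\lambda:=\psi+\epsilon\psi^*$. Then the automorphism $1+\lambda^{-1}\delta$ transforms $\psi$ into $\psi'$, modulo $\Fil^{n+1}$ and modulo a form $\chi-\epsilon\chi^*$ with $\chi$ in $\Fil^n$. By successive approximation, isometries lift. So do Lagrangians, since they arise from isometries with hyperbolic forms. Two lifts of one Lagrangian have a common complement, since complementarity can be checked modulo $I$.

The groups $L^q_*$ are the Witt groups of quadratic forms and formations \cite[\S 5]{Ran}. The statements above show that lifting defines an inverse to $L^q_*(A)\to L^q_*(A/I)$. Hence $L^q(A,I)\simeq 0$, and $L(A,I)\simeq F(A,I)$ by Corollary \ref{normal.3}.

By Lemma \ref{complete.4}, $L_n(A)\cong L_n(A/I)$ for $n<0$. These are the only negative homotopy groups of $\KR$. To prove $\kr(A,I)\simeq\KR(A,I)$, it therefore remains to compare $\ul\pi_0$. On underlying spectra, use $K_0(A)\cong K_0(A/I)$.

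On fixed points, admissibility implies that hermitian matrices lift, and hence so do unimodular hermitian forms on projective modules. Thus $\pi_0^{\Z/2}\kr$ and $\pi_0^{\Z/2}\KR$ both send $A\to A/I$ to a surjection. Every form is an orthogonal summand of a form on a free module. It follows that each of the two kernels consists of the differences of two forms on one free module that agree modulo $I$. It also follows that such a difference vanishes in one kernel if and only if it vanishes in the other.
\end{proof}

\section{Natural endomorphisms of \texorpdfstring{$F$}{F}}

This section is devoted to the proof of the following result.

\begin{thm}\label{endo.1}
Let $\alpha$ be a natural endomorphism of the functor $(A,I)\mapsto F(A,I)$ from complete pairs to spectra. Assume that for every $i\geq 0$, $\alpha$ is nonzero on the image of
\[
\pi_{2i}F(\F_2[[y]],(y))\to\pi_{2i}F(\F_2[y]/y^2,(y)).
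\]
Then $\alpha$ is an equivalence.
\end{thm}

\begin{const}
Let $U:=P_{\F_2}(\{a\},\{y\})$, where $a$ and $y$ are fixed letters. A basis element $[v]\otimes[v']$ of $H(U)$ has \emph{bidegree} $(m,n)$ if $v$ and $v'$ together contain $m$ letters $a$ and $n$ letters $y$. Set
\[
\omega:=(1-\phi)^{-1}(1+\theta)([a]\otimes[y])\in W(U).
\]
Its terms have bidegrees $(2^j,2^j)$ with $j\geq 0$.

Let $(P,J)$ be a free pair over $\F_2$, and let $x\in P$ and $x'\in J$ be symmetric. For $\eta\in W(U)$, we write $\eta(x,x')\in W(P)$ for the image of $\eta$ under $a\mapsto x$, $y\mapsto x'$. If $x\in\Fil^l$ and $x'\in\Fil^k$ with $k\geq 1$, then a term of bidegree $(m,n)$ is sent to weight $\geq ml+nk$. In particular,
\begin{equation}\label{lead}
\omega(x,x')\equiv(1+\theta)([x]\otimes[x'])\pmod{H_{\geq l+k+1}}.
\end{equation}
For $s\in S$, we set $\omega_s(x):=\omega(s,x)$ if $\lvert s\rvert=0$, and $\omega_s(x):=\omega(x,s)$ if $\lvert s\rvert=1$.
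\end{const}

\begin{lem}\label{endo.2}
Every $h\in W(P)$ of weight $\geq w\geq 1$ is a finite sum $\sum_{s\in S}\omega_s(x_s)$ with $x_s\in\Fil^{w-\lvert s\rvert}$ symmetric.
\end{lem}
\begin{proof}
Let $w'\geq w$, and let $x\in\Fil^{w-\lvert s\rvert}$ and $z\in\Fil^{w'-\lvert s\rvert}$ be symmetric. Replacing $x$ by $x+z$ changes a term of $\omega_s(x)$ of bidegree $(2^j,2^j)$ by an element of weight $\geq w'+(2^j-1)w$. Hence
\[
\omega_s(x+z)-\omega_s(x)\equiv(1+\theta)(s\otimes[z])\pmod{H_{\geq w'+1}}.
\]
The graded piece $(1+\theta)H_{w'}$ of $W(P)$ consists of sums over $s\in S$ of such elements. So we can solve for the $x_s$ one weight at a time, starting from $x_s=0$. The approximations converge in $P$, and the same estimate shows that $\omega_s$ is continuous.
\end{proof}

\begin{prop}\label{endo.3}
Under the assumptions of Theorem \ref{endo.1}, $\alpha$ is an equivalence on every free pair over $\F_2$.
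\end{prop}
\begin{proof}
Fix $i\geq 0$. By Proposition \ref{complete.3}, $\alpha$ acts on $\pi_{2i}$ as a natural additive endomorphism of $W(P)$, and we must show that this is bijective. Set $\eta:=\alpha(\omega)\in W(U)$. By naturality, $\alpha(\omega(x,x'))=\eta(x,x')$.

Step 1. \emph{$\alpha$ preserves the weight filtration.} The endomorphism $a\mapsto 0$ of $U$ kills $\omega$, so it kills $\eta$. Hence every term of $\eta$ has bidegree $(m,n)$ with $m,n\geq 1$. It follows that $\eta(x,x')$ has weight $\geq l+k$ for $x\in\Fil^l$ and $x'\in\Fil^k$. Now apply Lemma \ref{endo.2}.

Step 2. \emph{$\alpha$ acts on the graded pieces by a scalar.} The weight one part of $\eta$ lies in $(1+\theta)H_1(U)$. So it is a finite sum
\[
\sum_{m\geq 1}c_m(1+\theta)([a^m]\otimes[y]),\qquad c_m\in\F_2.
\]
Consider $P_{\F_2}(\{a,b\},\{y\})$ with all letters fixed. Here $[a]\otimes[byb]=[bab]\otimes[y]$. By \eqref{lead}, the element $\omega(a,byb)-\omega(bab,y)$ has weight $\geq 2$. By Step 1, so does $\eta(a,byb)-\eta(bab,y)$. This means
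\[
\sum_{m\geq 1}c_m(1+\theta)\big(([ba^mb]-[(bab)^m])\otimes[y]\big)=0.
\]
The palindromes $ba^mb$ and $(bab)^m$ for $m\geq 2$ are pairwise distinct. Hence $c_m=0$ for $m\geq 2$.

Thus, apart from $c_1(1+\theta)([a]\otimes[y])$, all terms of $\eta$ have bidegree $(m,n)$ with $m\geq 1$ and $n\geq 2$. For these, $ml+nk>l+k$. Comparing with \eqref{lead} and using Lemma \ref{endo.2}, we see that $\alpha$ is multiplication by $c_1$ on every graded piece of every $W(P)$.

Step 3. \emph{$c_1=1$.} Suppose $c_1=0$, and let $P:=\F_2[[y]]=P_{\F_2}(\emptyset,\{y\})$. Then $\alpha(W(P))$ has weight $\geq 2$. The basis $1\otimes[y^2]$, $y\otimes[y]$ of $H_2$ is fixed by $\theta$, so $(1+\theta)H_2=0$. Hence $\alpha(W(P))$ has weight $\geq 3$.

By Lemma \ref{endo.2}, each of its elements has the form $\omega(1,x)+\omega(x',y)$ with $x,x'\in(y^2)$. The two corresponding maps $U\to\F_2[y]/y^2$ factor through the endomorphisms $y\mapsto 0$ and $a\mapsto 0$ of $U$, respectively, and both of these kill $\omega$. So $\alpha(W(P))$ maps to zero in $\pi_{2i}F(\F_2[y]/y^2,(y))$. This contradicts the assumption on $\alpha$.

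Thus $\alpha$ is the identity on the graded pieces of the complete filtered group $W(P)$, and so it is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{endo.1}]
By Proposition \ref{endo.3} and Lemma \ref{complete.1}, $\alpha$ is an equivalence on all complete pairs of $\F_2$-algebras. By Lemma \ref{complete.1} again, it remains to treat a free pair $P:=P_\Z(X,Y)$.

For a simplicial commutative ring $R'$, let $F[R']$ be the realization of the simplicial spectrum $F(P_{R'},J)$. The groups $P_{R'}$, $P_{R'}/J$, and their invariants are exact functors of the abelian group $R'$. Since $F$ commutes with realizations, $F[-]$ preserves weak equivalences.

Choose a simplicial resolution $R\to\F_2$ by polynomial rings over $\Z$, and form the cosimplicial object $R^n:=R^{\otimes(n+1)}$. The map $R^n\to\F_2\otimes R^{\otimes n}$ is a weak equivalence to a simplicial $\F_2$-algebra. Hence $\alpha$ is an equivalence on $F[R^n]$. It therefore suffices to show that $F[\Z]\to\Tot F[R^\bullet]$ is an equivalence. Since $P/J=P_\Z(X,\emptyset)$, this follows if we show, for all $X$ and $Y$, that
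\begin{equation}\label{descent}
F(P)\to\Tot\,\lvert F(P_{R^\bullet})\rvert
\end{equation}
is an equivalence.

As a complex, $R^n$ is homotopy equivalent to a bounded complex of finite free abelian groups. So $P\otimes R^n\to P_{R^n}$ is a weak equivalence, both on underlying groups and on invariants. The functor $T=\Phi\THR$ is symmetric monoidal and commutes with realizations. Hence
\[
\lvert T(P_{R^n})\rvert\simeq T(P)\otimes_{T(\Z)}T(\F_2)^{\otimes(n+1)},
\]
where tensor powers are taken over $T(\Z)$. With $\mathfrak I:=\fib(T(\Z)\to T(\F_2))$, the fiber of the map from $T(P)$ to the $n$th partial totalization is $T(P)\otimes_{T(\Z)}\mathfrak I^{\otimes(n+1)}$.

The map $T(\Z)\to T(\F_2)$ is an isomorphism on $\pi_0$. So $\mathfrak I$ is connective, and $\mathfrak I\to T(\Z)$ factors through $\tau_{\geq 1}T(\Z)$. Hence $\mathfrak I^{\otimes(m+n)}\to\mathfrak I^{\otimes m}$ factors through an $n$-connective module. The fibers above thus form a tower of connective spectra whose homotopy groups are pro-zero.

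By the homotopy orbit spectral sequence, the same holds after applying $(-)_{h\Z/2}$, which commutes with partial totalizations. So the analogue of \eqref{descent} is an equivalence for $T$ and for $T_{h\Z/2}$. We conclude by \eqref{built}.
\end{proof}

\section{The real trace for nilpotent and henselian ideals}

Let $R$ be a commutative $\F_2$-algebra. By Lemma \ref{complete.2}(1), a unit $u\in R=\pi_{2i}G(\Sigma^iR)$ defines a class $\langle u\rangle_i\in L_{2i}(R)$ for $i\geq 0$. For $i=0$, this is the class of the rank one form $\langle u\rangle$.

\begin{lem}\label{trace.1}
There is a natural isomorphism $\pi_{2i}K(R)^{t\Z/2}\cong\pi_0K(R)^{t\Z/2}$ sending $\Xi\langle u\rangle_i$ to $\Xi\langle u\rangle_0$.
\end{lem}
\begin{proof}
The map $\Xi$ factors through the $L$-theory of the homotopy symmetric structure $\Qo^s$. Since $-1=1$ in $R$, the functor $\Sigma^{-i}$ is an equivalence of Poincar\'e $\infty$-categories from $\Qo^s$ to $(\Qo^s)^{[-2i]}$, see \cite[\S 3.5]{CDH1}. It sends $\langle u\rangle_0$ to $\langle u\rangle_i$. Now use (L3) and the naturality of $\Xi$.
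\end{proof}

\begin{thm}\label{trace.2}
For every complete pair $(A,I)$, every real trace at $2$ induces an equivalence
\[
\Phi\kr(A,I)\xrightarrow{\simeq}\Phi\TCR(A,I;2).
\]
\end{thm}
\begin{proof}
By Proposition \ref{complete.5} and Theorem \ref{DMP}, both sides are naturally equivalent to $F(A,I)$. So the trace gives a natural endomorphism $\alpha$ of $F$. We check the hypothesis of Theorem \ref{endo.1}.

Let $R:=\F_2[y]/y^2$. The class $\xi:=\langle 1+y\rangle_i-\langle 1\rangle_i\in L_{2i}(R,(y))$ comes from $L_{2i}(\F_2[[y]],(y))$. Since the trace is a map of $\Z/2$-spectra, the image of $\alpha(\xi)$ in $\pi_{2i}\TC(R,(y);2)^{t\Z/2}$ is the image of $\Xi(\xi)$ under
\[
K(R,(y))^{t\Z/2}\to\TC(R,(y);2)^{t\Z/2}.
\]
This map is an equivalence by McCarthy's theorem, because the Tate construction of a bounded below spectrum depends only on its $2$-completion. So it suffices to show $\Xi(\xi)\neq 0$. By Lemma \ref{trace.1}, we may assume $i=0$.

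We have $R^\times=\{1,1+y\}=K_1(R)$, and $\tau_{\leq 1}K(R,(y))\simeq\Sigma\rH R^\times$. The groupoid $BR^\times$ of free modules of rank one maps by an equivariant equivalence to the $1$-truncation of the rank one component of $\Omega^\infty K(R)$. The set $\pi_0(BR^\times)^{h\Z/2}=H^1(\Z/2;R^\times)$ classifies rank one forms. The forms $\langle 1+y\rangle$ and $\langle 1\rangle$ are not isomorphic, since $1+y$ is not a square. Hence $\Xi(\xi)$ has nonzero image in
\[
\pi_0(\Sigma\rH R^\times)^{t\Z/2}=H^1(\Z/2;R^\times).\qedhere
\]
\end{proof}

In the next lemma, commutative rings may have any involution.

\begin{lem}\label{trace.3}
Let $\mathcal F$ be a functor from pairs to abelian groups that commutes with filtered colimits and vanishes on complete pairs. Then $\mathcal F$ vanishes on every admissible henselian pair $(A,I)$ with $A$ commutative.
\end{lem}
\begin{proof}
Let $A_1\subset A$ be a finitely generated invariant subring, with image $B_1\subset A/I$. The ring $B_1^{\Z/2}$ is finitely generated by Noether's theorem. Adjoining symmetric lifts of its generators to $A_1$, we get a finitely generated invariant subring $A_0$ such that $(A_0,I_0)$ is admissible, where $I_0:=I\cap A_0$. So $(A,I)$ is a filtered colimit of henselizations $(A_0^h,I_0^h)$ of such pairs, and it suffices to treat these.

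The ring $A_0$ is finite over the finitely generated ring $C:=A_0^{\Z/2}$. Set $\mathfrak a:=I_0\cap C$. The identity $x^2=x(x+\ol x)-x\ol x$ shows that $\mathfrak aA_0$ and $I_0$ have the same radical. Let $C^h$ and $\widehat C$ be the henselization and the completion of $C$ along $\mathfrak a$. Then $A_0^h=A_0\otimes_CC^h$, and the $I_0$-adic completion of $A_0$ is $\widehat A_0=A_0\otimes_C\widehat C$.

The map $C^h\to\widehat C$ is regular. By Popescu's theorem \cite{Pop}, $\widehat C$ is a filtered colimit of smooth $C^h$-algebras $C_\lambda$. Make $A_\lambda:=A_0\otimes_CC_\lambda$ into a pair using the kernel of $A_\lambda\to\widehat A_0\to A_0/I_0$. By Elkik's theorem \cite{Elk}, the map $C_\lambda\to C/\mathfrak a$ lifts to a retraction $C_\lambda\to C^h$. This induces a retraction of pairs $A_\lambda\to A_0^h$.

Hence $\mathcal F(A_0^h,I_0^h)$ injects into the colimit $\mathcal F(\widehat A_0,\widehat I_0)$. The latter vanishes, since $(\widehat A_0,\widehat I_0)$ is a complete pair.
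\end{proof}

\begin{thm}\label{main}
Let $(A,I)$ be an admissible pair. Assume that $I$ is nilpotent, or that $A$ is commutative (with any involution) and $(A,I)$ is henselian. Then $\kr(A,I)\simeq\KR(A,I)$, and every real trace at $p$ induces an equivalence
\[
\KR(A,I;\Z_p)\simeq\TCR(A,I;\Z_p).
\]
\end{thm}
\begin{proof}
Consider the following three functors of pairs:
\[
L^q(A,I),\qquad\cofib\big(\kr(A,I)\to\KR(A,I)\big),\qquad\cofib\big(\Phi\kr(A,I)\to\Phi\TCR(A,I;2)\big),
\]
the last one being defined when $p=2$. They commute with filtered colimits, using Theorem \ref{DMP} for the last one. They vanish on complete pairs by Proposition \ref{complete.5} and Theorem \ref{trace.2}. By Lemma \ref{trace.3}, applied to their homotopy groups, they vanish in the henselian case too.

It remains to show that $\kr(A,I)/p\to\TCR(A,I;p)/p$ is an equivalence after applying $i^*$ and $\Phi$. For $i^*$, this is \cite{McC} in the nilpotent case and \cite[Theorem A]{CMM} in the henselian case. For $\Phi$ and $p=2$, we have just proved it. If $p$ is odd, then $\Phi\kr(A,I)\simeq F(A,I)$ and $\Phi\TCR(A,I;p)\simeq T(A,I)$ have $2$-power torsion homotopy groups, so both vanish modulo $p$.
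\end{proof}

\section{Real \texorpdfstring{$K$}{K}-theory of local rings and truncated polynomial algebras}

In this section, all rings are commutative with trivial involution, and we fix a real trace.

\begin{thm}\label{app.1}
Let $A$ be a henselian local ring with residue field $k$ of characteristic $p$.
\begin{enumerate}
\item[\textup{(1)}] If $k$ is perfect, then $\kr(A;\Z_p)\simeq\tau_{\geq 0}\TCR(A;\Z_p)$.
\item[\textup{(2)}] If $k$ is separably closed, then $\kr(A;\Z_p)\simeq\TCR(A;\Z_p)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $Q(A)$ be the cofiber of $\kr(A;\Z_p)\to\TCR(A;\Z_p)$. Theorem \ref{main} gives $Q(A)\simeq Q(k)$.

(1) We claim $\kr(k;\Z_p)\simeq\rH\ul{\Z_p}$. The underlying spectrum is $\rH\Z_p$ by \cite{Kra}, and $\Phi\kr(k)=\tau_{\geq 0}L(k)$. If $p$ is odd, then the groups $L_n(k)$ are killed by $4$, so they disappear after $p$-completion. If $p=2$ and $n\geq 0$, then $L_n(k)$ is $\Z/2$ for even $n$ and $0$ for odd $n$, see \cite[\S 1.3]{CDH3}. By Lemma \ref{trace.1}, $\Xi\langle 1\rangle_i$ generates $\pi_{2i}(\rH\Z_2)^{t\Z/2}$. So $\Xi$ is the connective cover, and the claim follows.

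By \cite{DMP}, we have $\TCR(k;\Z_p)\simeq\rH\ul{\Z_p}\oplus\Sigma^{-1}\rH\ul C$, where $C$ is the cokernel of $1-\mathrm{Frob}$ on the Witt vectors of $k$. The trace is an isomorphism on the underlying $\pi_0$. Hence $Q(A)\simeq Q(k)\simeq\Sigma^{-1}\rH\ul C$. Since $\kr(A;\Z_p)$ is connective, this proves (1).

(2) The functor $Q/p$ commutes with filtered colimits, by \cite{CMM} on underlying spectra and by Theorem \ref{DMP} on geometric fixed points. So every homotopy class of $Q(k)/p$ comes from a smooth $\F_p$-subalgebra $B\subset k$. The inclusion extends to the strict henselization $B'$ of $B$ at a closed point, since $k$ is separably closed. The residue field of $B'$ is $\ol\F_p$, for which $C=0$. Hence $Q(B')\simeq 0$, and the class vanishes.
\end{proof}

\begin{thm}
Let $A$ be a noetherian ring that is complete along an ideal $I$. If the Frobenius of $A/p$ is finite, then $\KR(A;\Z_p)\simeq\lim_n\KR(A/I^n;\Z_p)$.
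\end{thm}
\begin{proof}
Set $A_n:=A/I^n$, and work relative to $A/I$. The relative terms are uniformly bounded below, so $\Phi$ commutes with the limit. On underlying spectra, the statement is the continuity theorem of \cite{CMM}. By Proposition \ref{complete.5}, it remains to show $F(A)\simeq\lim F(A_n)$ when $p=2$. By \eqref{built}, it suffices to show $T(A)\simeq\lim T(A_n)$.

The homotopy groups of $M(A)$ are $A/2$ and the $2$-torsion of $A$, with $A$ acting through squares. They are finite $A$-modules by assumption. By the Artin--Rees lemma, $M(A)\otimes_AA_n\to M(A_n)$ is a pro-isomorphism on each homotopy group. Taking tensor squares over $A_n$, so is $T(A)\otimes_AA_n\to T(A_n)$. The groups $\pi_jT(A)$ are finite $A$-modules, so $T(A)\simeq\lim T(A)\otimes_AA_n$.
\end{proof}

For the remaining results, we identify $\TCR(A;\Z_p)$ with the spectrum of the same name in \cite{Par}, using \cite{QS}. By \cite[Theorem 10.1]{Par}, for a quasisyntomic ring $A$ it has a natural complete exhaustive filtration with graded pieces $\Sigma^{n+n\sigma}\rH\ul{\Z_p(n)(A)}$. The underline denotes the associated complex of constant Mackey functors, which is how we read the functor $\iota$ in loc.\ cit. Theorem \ref{main} now gives the following.

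\begin{cor}\label{app.3}
Let $(A,I)$ be a henselian pair such that $A$ and $A/I$ are quasisyntomic. Then $\KR(A,I;\Z_p)$ has a natural complete exhaustive filtration whose $n$th graded piece is $\Sigma^{n+n\sigma}\rH\ul{\Z_p(n)(A,I)}$.
\end{cor}

\begin{thm}\label{app.4}
Let $k$ be a perfect field of characteristic $p$, and let $e\geq 1$. Set $A_t:=\W_{et}(k)/V_e\W_t(k)$, where $\W_m$ denotes the big Witt vectors of length $m$. Then
\[
\KR(k[x]/x^e,(x))\simeq\bigoplus_{t\geq 1}\Sigma^{t-1+t\sigma}\rH\ul{A_t}.
\]
\end{thm}
\begin{proof}
Set $Y:=\Sigma\KR(k[x]/x^e,(x))$. By Hesselholt--Madsen \cite{HM}, $i^*Y$ has the homotopy groups $A_t$ in the degrees $2t\geq 2$, and no others. The homotopy groups of $\Phi Y=\Sigma F(k[x]/x^e,(x))$ have bounded $2$-power exponent in each degree, and they vanish if $p$ is odd. Hence $Y$ is $p$-complete.

By Sulyma \cite[Theorem 1.1]{Sul}, the relative syntomic complex of weight $t\geq 1$ is $A_t[-1]$. It vanishes in weight $0$. So Corollary \ref{app.3} gives a complete filtration on $Y$ with graded pieces $\Sigma^{t+t\sigma}\rH\ul{A_t}$. By \cite[Lemma 5.10]{Par}, $Y$ is strongly even. In particular $\pi^{\Z/2}_{t+t\sigma}Y\cong A_t$.

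By Theorem \ref{main}, $Y$ is a module over $\tau_{\geq 0}\TCR(\F_p;\Z_p)\simeq\rH\ul{\Z_p}$, and hence over $\rH\ul\Z$. Choose a resolution $0\to C_1\to C_0\to A_t\to 0$ by free abelian groups. The resulting module map $\Sigma^{t+t\sigma}\rH\ul{C_0}\to Y$ is null on $\Sigma^{t+t\sigma}\rH\ul{C_1}$, so it extends to $\Sigma^{t+t\sigma}\rH\ul{A_t}$.

The sum of these maps over $t$ is an underlying equivalence between strongly even spectra. It is therefore an equivalence by \cite[Lemma 3.4]{HiM}.
\end{proof}

\begin{exm}
The groups $\pi_*^{\Z/2}\Sigma^{t\sigma}\rH\ul{A_t}$ are the homology of the cellular complex
\[
A_t\xleftarrow{2}A_t\xleftarrow{0}A_t\xleftarrow{2}\cdots
\]
in degrees $0,\ldots,t$. Hence for $n\geq 0$, the Grothendieck--Witt groups of symmetric bilinear forms are
\[
\GW_n(k[x]/x^e)\cong\GW_n(k)\oplus\bigoplus_{(n+1)/2\leq t\leq n+1}A_{t,n},
\]
where
\[
A_{t,n}:=
\left\{
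\begin{array}{ll}
\ker(2\colon A_t\to A_t)&\text{if $n-t$ is even},\\
A_t/2&\text{if $n-t$ is odd and $n\neq 2t-1$},\\
A_t&\text{if $n-t$ is odd and $n=2t-1$}.
\end{array}
\right.
\]
For instance, $\GW_0(\F_2[x]/x^4)\cong\Z\oplus(\Z/2)^2$. Applying $\Sigma^{2-2\sigma}$ and $\Sigma^{4-4\sigma}$ to Theorem \ref{app.4} gives the groups for alternating and quadratic forms in the same way.
\end{exm}

\begin{rmk}
Theorem \ref{app.1}(1) applies to $k[x]/x^e$ and to $\Z/p^n$. So the computations of $\TCR$ for these rings in \cite[\S 10]{Par} describe connective real $K$-theory unconditionally. Theorem \ref{app.4} also explains the degeneration found in \cite[Theorem 10.3]{Par}, since the relative part of the filtration splits.
\end{rmk}

\end{document}
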